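\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CCC}{\hat{\mathbb{C}}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Group-invariant Peano curves are dense]
{Every sphere-filling curve is a limit of group-invariant ones}
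\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To each closed hyperbolic $3$-manifold which fibers over the circle,
Cannon and Thurston associated a sphere-filling curve invariant under the
fundamental group. We prove that, for any cocompact Kleinian group,
\emph{every} continuous map of the circle onto the sphere is a uniform
limit of curves invariant under subgroups of finite index. In
particular, every closed hyperbolic $3$-manifold has a finite cover with a
Cannon-Thurston map which crosses itself, and which therefore comes from
no fibration and no quasigeodesic flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\PSL(2,\CC)$ be a lattice. A \textit{$\Gamma$-invariant
Peano curve}, or \textit{Cannon-Thurston map}, is a continuous map from
$S^1$ to the Riemann sphere $\CCC$ which is equivariant for some action of
$\Gamma$ on $S^1$. Such a map is necessarily onto. The first examples were
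found by Cannon and Thurston \cite{CT}, for closed surface bundles over the
circle.

The order in which such a curve fills the sphere has turned out to be
closely tied to the quotient manifold. For once-punctured-torus bundles,
Cannon and Dicks \cite{CD} recorded this order in a fractal tessellation
of the plane, and Dicks and Sakuma \cite{DS} proved that this tessellation
and the canonical triangulation of the cusp determine each other.
Gu\'eritaud \cite{Gueritaud} extended the correspondence to layered
veering triangulations, and Manning, Schleimer and Segerman \cite{MSS}
showed that every veering triangulation has a Cannon-Thurston map from
which it can be recovered. For closed manifolds, further curves were
obtained from pseudo-Anosov and quasigeodesic flows by Fenley
\cite{Fenley1,Fenley2} and Frankel \cite{Frankel}, and from Anosov
foliations by Buckminster \cite{Buckminster}. Calegari and Loukidou
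\cite{CL} proved that the invariant curves of a special shape, which they
call CaTherine wheels, correspond bijectively to the pseudo-Anosov flows
without perfect fits. Fenley, Mann and Potrie \cite{FMP} used invariant
Peano curves to disprove Verjovsky's conjecture on Anosov flows. They
raised the question of classifying these curves and describing their
general properties.

In view of these results, one might expect that invariance restricts the
way in which a curve can fill the sphere, and even that every invariant
curve comes from a flow. Our aim is to show that neither is true. We prove
that, if $\Gamma$ is cocompact, then \textit{every continuous surjection
$S^1\to\CCC$ is a uniform limit of Peano curves invariant under subgroups
of finite index in $\Gamma$} (Theorem \ref{maintheorem}). The curve of a
fibration or of a quasigeodesic flow bounds an embedded plane in $\HH^3$,
and so it cannot cross itself. We thus obtain Cannon-Thurston maps, circle
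actions and $4$-dimensional Anosov flows which do not come from any
quasigeodesic flow (Corollary \ref{cor.exotic}).

The theorem is proved by cutting the curve of a virtual fiber into finitely
many arcs and running through them in a new order. This spoils the local
structure of the curve at only finitely many points. If these defects can
be matched in pairs, then the new order can be made invariant, first under
a Schottky group and then under a subgroup of finite index. The heart of
the matter is that the defects can be made to match, whatever curve is
being approximated. This comes from Whitney's formula for the rotation
number of a plane curve \cite{Whitney}.

The two extension steps are modeled on Klein's combination theorem
\cite{Maskit} and on Scott's geometric use of separability \cite{Scott},
and they depend on Agol's theorems \cite{Agol}. We also use D.~Thurston's
triple-crossing diagrams \cite{DThurston}, and the classical device of
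splicing circuits together at the vertices of a graph. In a planar setting,
that device appears in Meyer's construction of invariant Peano curves for
Thurston maps \cite{Meyer}.

The sections are arranged as follows. In Section \ref{sec.CT}, we recall
the Cannon-Thurston map of a closed bundle and fix our conventions. In
Section \ref{sec.agree}, we prepare a way of gluing curves. In Sections
\ref{sec.Schottky} and \ref{sec.spread}, we carry out the two extension
steps (Propositions \ref{prop.Schottky} and \ref{prop.spread}). In Section
\ref{sec.diagram}, we approximate an arbitrary sphere-filling curve by a
planar diagram whose vertices match in pairs (Proposition
\ref{prop.diagram}), and in Section \ref{sec.realize} we build this diagram
out of arcs of the Cannon-Thurston map (Proposition \ref{prop.realize}).
Section \ref{sec.main} contains the main theorem and its consequences.

\section{The Cannon-Thurston map of a closed bundle}
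\label{sec.CT}

Until Section \ref{sec.main}, $\Gamma\subset\PSL(2,\CC)$ is the group of a
closed hyperbolic $3$-manifold which fibers over the circle with orientable
fiber. We give $\CCC$ the visual metric from a point $o\in\HH^3$. For
$g\in\Gamma-\{1\}$, we write $g^+$ and $g^-$ for its attracting and
repelling fixed points in $\CCC$.

Let $S^1$ be the circle at infinity of the universal cover of the fiber.
The group $\Gamma$ acts on $S^1$, preserving the orientation and the two
lifted invariant laminations of the monodromy. Draw these laminations in two
copies, $\DD_+$ and $\DD_-$, of the closed hyperbolic disk, and glue the
copies along $S^1$ to obtain a sphere $\Sigma$. Orient $\Sigma$ so that
$\DD_+$ lies on the left of $S^1$. Then $\Sigma$ is partitioned into
\textit{pieces}: the closures of the complementary regions, which are
finite-sided ideal polygons; the closures of the leaves which are not sides
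of polygons; and the remaining points of $S^1$. We use the following two
results.

\begin{theorem}[Cannon-Thurston \cite{CT}]
\label{thm.CT}
There is a continuous surjection $q:\Sigma\to\CCC$ whose fibers are exactly
the pieces, and whose restriction $\kappa:S^1\to\CCC$ is
$\Gamma$-equivariant.
\end{theorem}

\begin{theorem}[Calegari-Loukidou {\cite[Introduction and Section 1]{CL}}]
\label{thm.CL}
For each closed interval $I\subset S^1$, the set $\kappa(I)$ is a closed
topological disk whose boundary contains $\kappa(\partial I)$. Intervals
with disjoint interiors have images with disjoint interiors.
\end{theorem}

Since the fibers of $q$ are connected, so is the $q$-preimage of any
connected set. Applying Theorem \ref{thm.CL} to $I$ and the complementary
interval, we obtain
\begin{equation}
\label{eq.interior}
\kappa^{-1}(\operatorname{int}\kappa(I))\subset\operatorname{int}I.
\end{equation}

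A periodic point of the monodromy with $k\ge2$ prongs gives a non-trivial
element $g\in\Gamma$ which fixes the $k$ ideal points of a piece in $\DD_+$
and the $k$ ideal points of a piece in $\DD_-$. These two sets alternate on
$S^1$ (see \cite{CB}). The two pieces are mapped to the two fixed points of
$g$. After inverting $g$ if necessary, the piece in $\DD_+$ is $q^{-1}(g^+)$
and the piece in $\DD_-$ is $q^{-1}(g^-)$.

\begin{convention}
We fix such an element $g_0$ for a singular point, with $p\ge3$ prongs, and
such an element $g_1$ for a regular periodic point, with $2$ prongs. We put
$X^{\pm}=\Gamma g_1^{\pm}\subset\CCC$. For $g=g_0$ or $g_1$, we denote by
$I_1,\dots,I_{2k}$ the components of $S^1-\kappa^{-1}\{g^+,g^-\}$ in
positive cyclic order. We number them so that $\kappa$ runs from $g^-$ to
$g^+$ on $I_j$ when $j$ is odd.
\end{convention}

\begin{lemma}
\label{lemma.separate}
If $a,b\in\DD_\pm$ and $q(a)\ne q(b)$, then $a$ and $b$ are separated in
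$\DD_\pm$ by a leaf $q^{-1}(z)$ with $z\in X^\pm$.
\end{lemma}

\begin{proof}
The geodesic from $a$ to $b$ is not contained in a piece, so it crosses some
leaf transversely. This is an open condition on the leaf. Since the
lamination of the fiber is minimal, the orbit of $q^{-1}(g_1^\pm)$ is dense
among the leaves.
\end{proof}

Let $Z$ be a non-empty finite subset of
$\Gamma g_0^+\cup\Gamma g_0^-\cup X^+\cup X^-$. Collapse each piece
$q^{-1}(z)$, $z\in Z$, to a point. We obtain a sphere $\Sigma_Z$, in which
the image of $S^1$ is a connected directed graph $G_Z$ with vertex set $Z$.
We continue to write $q$ for the induced map $\Sigma_Z\to\CCC$. The faces of
$G_Z$ are called \textit{cells}. Each cell is bounded by a directed cycle.
It is a \textit{left} or a \textit{right} cell according as it comes from
$\DD_+$ or $\DD_-$. We note two properties.

\begin{enumerate}[(G1)]
\item
At a vertex $\gamma g^\pm$, the edge ends are the ends of
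$\gamma I_1,\dots,\gamma I_{2k}$, and they lie around the vertex in this
order. They are alternately incoming and outgoing, and the corner between
the ends $2i$ and $2i+1$ belongs to a left cell.
\item
Given $\delta>0$, we can add finitely many points of $X^+\cup X^-$ to $Z$
so that the $q$-image of each cell has diameter at most $\delta$.
\end{enumerate}
Property (G2) follows from Lemma \ref{lemma.separate}, because the pairs
$(a,b)$ whose images are at distance at least $\delta$ form a compact set.

For $g=g_0$, let $U_j$ be the interior of $\kappa(\overline{I_j})$. By
Theorem \ref{thm.CL}, there is an arc $\alpha_j$ joining $g_0^-$ and $g_0^+$
whose interior lies in $U_j$. We direct it from $g_0^-$ to $g_0^+$ when $j$
is odd, and the other way when $j$ is even.

\begin{lemma}
\label{lemma.arcs}
The arcs $\alpha_1,\dots,\alpha_{2p}$ have disjoint interiors and lie around
$g_0^\pm$ in this cyclic order.
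\end{lemma}

\begin{proof}
The sets $U_j$ are disjoint. The common endpoint of $I_j$ and $I_{j+1}$ lies
in one of the polygons $q^{-1}(g_0^\pm)$. By Lemma \ref{lemma.separate}, a
leaf separates it from the other polygon. This leaf has one endpoint in each
of $I_j$ and $I_{j+1}$. Hence $\kappa(I_j\cup I_{j+1})$ is connected. It
contains the interiors of $\alpha_j$ and $\alpha_{j+1}$, and by
\eqref{eq.interior} it misses all the other arcs. So $\alpha_j$ and
$\alpha_{j+1}$ are adjacent.
\end{proof}

\begin{convention}
\label{conv.orient}
We orient $\CCC$ so that the region between $\alpha_{2i}$ and
$\alpha_{2i+1}$ lies on the left of these arcs.
\end{convention}

\section{Curves which agree over an open set}
\label{sec.agree}

By a \textit{curve} we mean a non-constant continuous map from an oriented
circle to $\CCC$, considered up to orientation-preserving
reparametrization. We write $\dist(c,c')$ for the infimum, over
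parametrizations, of the uniform distance between $c$ and $c'$. Every Cauchy
sequence converges, since a subsequence can be parametrized so as to
converge uniformly.

A curve is \textit{light} if it is constant on no interval. Collapsing the
maximal intervals of constancy replaces any curve by a light curve at
distance zero, and we always take limits to be light. On a light curve, arcs
with small image are short. So, by the Arzel\`a-Ascoli theorem applied to
reparametrizations, two light curves at distance zero are equal. A curve $c$
is \textit{invariant} under $\gamma$ if $\gamma\circ c$ and $c$ are the same
curve.

\begin{definition}
(1) A curve $c$ is \textit{good} if it is onto and the points $s$ with
$c^{-1}(c(s))=\{s\}$ are dense in its circle.

(2) Two curves $c$ and $c'$ \textit{agree over} an open set $U\subset\CCC$
if there is a bijection $\phi:c^{-1}(U)\to c'^{-1}(U)$ which preserves the
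cyclic order and satisfies $c'\circ\phi=c$. They \textit{agree near} $z$ if
they agree over some neighborhood of $z$.
\end{definition}

Such a bijection is automatically a homeomorphism. It should be kept in mind
that it preserves the cyclic order of the whole of $c^{-1}(U)$, and not only
the order on each component. Good curves are light. The curve $\kappa$ is
good: inside any interval we can choose nested closed intervals $J_n$,
shrinking to a point $s$, with
$\kappa(J_{n+1})\subset\operatorname{int}\kappa(J_n)$, and then
$\kappa^{-1}(\kappa(s))=\{s\}$ by \eqref{eq.interior}.

In Sections \ref{sec.agree}--\ref{sec.spread}, a disk in $\CCC$ means a
round disk.

\begin{lemma}
\label{lemma.agree}
Let $c$ and $c'$ be good curves.
\begin{enumerate}[\normalfont(1)]
\item
If they agree near every point, then $c=c'$.
\item
Suppose they agree over $\CCC-K$, where $K$ is a finite union of closed disks
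and each component of $K$ has diameter at most $r$. Then $\dist(c,c')\le r$.
\item
Suppose they agree over $B-D$, where $B$ is an open disk and $D\subset B$ is
a closed disk. Then there is a good curve which agrees with $c$ over
$\CCC-D$ and with $c'$ over $B$. It is obtained from $c$ by replacing
finitely many arcs with image in $B$ by other such arcs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each local bijection is determined on a dense set, so it is unique.
Hence the local bijections patch together to an orientation-preserving
homeomorphism.

(2) We may assume $K\ne\CCC$. Let $N$ be the open $\eta$-neighborhood of
$K$, with $\eta$ small. Only finitely many components of $c^{-1}(N)$ meet
$c^{-1}(K)$. The closed arcs between them are identified with arcs of $c'$.
Each remaining arc of $c'$ is mapped into the same component of $N$ as the
corresponding arc of $c$. So $\dist(c,c')\le r+2\eta$.

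(3) Identify $c^{-1}(B-D)$ with $c'^{-1}(B-D)$, and call this set $E$. Two
points $s,t\in E$ bound an arc $[s,t]$ on each circle, and the two arcs
contain the same points of $E$. The image of either arc meets $D$ if and
only if the closure of the image of $[s,t]\cap E$ does. The same holds with
$\CCC-B$ in place of $D$.

Choose an open disk $B_0\supset D$ with closure in $B$. The components of
$c^{-1}(B_0)$ which meet $c^{-1}(D)$ are finitely many arcs with endpoints
in $E$. By the last paragraph, they correspond exactly to the components of
$c'^{-1}(B_0)$ which meet $c'^{-1}(D)$. Replace the former arcs by the
latter. For the new curve, the preimage of $\CCC-D$ consists of the
unchanged part of $c$ and the points of $E$ in the new arcs. The preimage of
$B$ consists of the new arcs and the points of $E$ outside them. This gives
the two agreements, and they imply that the new curve is good.
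\end{proof}

The next lemma provides the action on the circle.

\begin{lemma}
\label{lemma.action}
For each good curve $c_0$ there is $\eta>0$ with the following property. Let
$c$ be a light curve with $\dist(c,c_0)<\eta$ which is invariant under a
subgroup $\Gamma'$ of finite index in $\Gamma$. Then almost every point of
$\CCC$ has exactly one $c$-preimage, and $c$ is equivariant for a minimal
orientation-preserving action of $\Gamma'$ on its circle.
\end{lemma}

\begin{proof}
Let $z_0$ have a single $c_0$-preimage, and let $B$ be the closed disk of
radius $1$ about $z_0$. There are a smaller open disk $B'$ about $z_0$ and
$\eta>0$ such that, if $\dist(c,c_0)<\eta$, then $c^{-1}(B')$ lies in an arc
with image in $B$.

The image of $c$ is closed and invariant, so $c$ is onto. By ergodicity of
the geodesic flow, for almost every $z$, every tail of the ray from $o$ to
$z$ is dense in the unit tangent bundle of $\HH^3/\Gamma'$. For such $z$,
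there are $\gamma_n\in\Gamma'$ such that $\gamma_n^{-1}o\to z$, such that
$\gamma_nz\to z_0$, and such that $\gamma_no$ tends to the antipode of
$z_0$. Then $\gamma_n^{-1}B$ shrinks to $z$. By invariance, for large $n$
the set $c^{-1}(z)$ lies in an arc with image in $\gamma_n^{-1}B$. Since $c$
is light, $c^{-1}(z)$ is a single point.

Suppose an orientation-preserving homeomorphism $\phi$ satisfies
$c\circ\phi=c$. By the above it has a fixed point. If it were not the
identity, then $c$ would be constant on each interval of points which it
moves. So for each $\gamma\in\Gamma'$ there is a unique
orientation-preserving $\rho(\gamma)$ with
$c\circ\rho(\gamma)=\gamma\circ c$, and $\rho$ is an action.

Suppose that $J$ is a complementary interval of a non-empty closed invariant
set. Let $z\ne z'$ be points of $c(J)$. Choose $\gamma_n\in\Gamma'$ so that
$\gamma_n^{-1}o$ tends to $z$ within bounded distance of the geodesic from
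$z'$ to $z$. Then the diameters of $c(\rho(\gamma_n)J)$ are bounded below.
Distinct translates of $J$ are disjoint, so infinitely many of the intervals
$\rho(\gamma_n)J$ coincide. Hence $z$ is a limit point of the stabilizer of
$J$. But this stabilizer fixes the image of an endpoint of $J$, so it has at
most two limit points. This is absurd, since $c(J)$ is infinite.
\end{proof}

\section{Rearrangements and Schottky groups}
\label{sec.Schottky}

A \textit{rearrangement} is a curve obtained by cutting $S^1$ into finitely
many closed arcs and running through the restrictions of $\kappa$ to them,
each once and in the positive direction, in some cyclic order for which
consecutive endpoints have the same image. Rearrangements are good.

Let $g$ be $g_0$ or $g_1$. A \textit{state} for $g$ is a cyclic order $\pi$
of $\{1,\dots,2k\}$ in which odd and even numbers alternate. Running through
the intervals $\overline{I_j}$ in the order $\pi$ gives a rearrangement
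$\kappa_{g,\pi}$. It is $g$-invariant, because $g$ preserves each $I_j$. For
$g_1$, the only state other than $(1,2,3,4)$ is $(1,4,3,2)$.

\begin{definition}
\label{def.balanced}
A rearrangement $c$ is \textit{balanced} if there are distinct points
$x_1,\dots,x_m,y_1,\dots,y_m$, with $m\ge1$, satisfying the following
conditions.
\begin{enumerate}[(i)]
\item
The curve $c$ agrees with $\kappa$ near every other point.
\item
For each $i$ there are $g\in\{g_0,g_1\}$, a state $\pi$ for $g$, and
$\gamma,\gamma'\in\Gamma$, such that $c$ agrees with $\gamma\kappa_{g,\pi}$
near $x_i=\gamma g^+$ and with $\gamma'\kappa_{g,\pi}$ near
$y_i=\gamma'g^-$.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop.Schottky}
Let $c$ be a balanced rearrangement and let $\eps>0$. Then there are a
Schottky group $H\subset\Gamma$ and an $H$-invariant good curve $c_H$, with
$\dist(c,c_H)<\eps$, which agrees with $\kappa$ near every point outside the
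limit set of $H$.
\end{proposition}

\begin{proof}
Fix $i$, and use the notation of Definition \ref{def.balanced}(ii). Take a
coordinate in which $g(z)=\mu z$ with $|\mu|<1$. For a large integer $N$,
put $r=|\mu|^{N/2}$ and
\begin{align*}
h_i&=\gamma g^N\gamma'^{-1}, & D_i&=\gamma\{|z|\le r\}, &
B_i&=\gamma\{|z|<2r\},\\
h_{-i}&=h_i^{-1}, & D_{-i}&=\gamma'\{|z|\ge 2/r\}, &
B_{-i}&=\gamma'\{|z|>1/r\}.
\end{align*}
As $N\to\infty$, the disks $B_i$ and $B_{-i}$ shrink to $x_i$ and $y_i$. So
we may assume that the $2m$ disks $B_{\pm i}$ have disjoint closures and
diameters less than $\eps$, and that the agreements in (ii) hold over them.
For indices of either sign we have
\[
h_i(\CCC-D_{-i})=B_i,\qquad h_i(\CCC-B_{-i})=D_i.
\]
Hence $h_1,\dots,h_m$ freely generate a Schottky group $H$, whose domain of
discontinuity is the union of the translates of $U=\CCC-\bigcup_iD_i$ (see
\cite{Maskit}).

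Since $\kappa_{g,\pi}$ is $g$-invariant, both $c$ and $h_ic$ agree with
$\gamma\kappa_{g,\pi}$ over $B_i-D_i$ when $i>0$. Applying $h_i^{-1}$ as
well, we see that, for indices of either sign,
\begin{equation}
\label{eq.annulus}
\text{$c$ and $h_ic$ agree over $B_i-D_i$.}
\end{equation}

Let $T$ be a finite subtree of the Cayley tree of $H$. For $h\in T$, let
$V_h$ be the complement of the disks $D_i$ with $hh_i\in T$. We claim that
the sets $hV_h$ cover $\CCC$, and that there is a good curve $c_T$ which
agrees with $hc$ over $hV_h$ for every $h\in T$. If $T=\{h\}$, take $hc$.
Suppose we add to $T$ a new vertex $hh_i$ adjacent to $h\in T$. Then $c_T$
agrees with $hc$ over $hB_i$. By \eqref{eq.annulus} and Lemma
\ref{lemma.agree}(3), there is a good curve which agrees with $c_T$ outside
$hD_i$ and with $hh_ic$ over $hB_i=hh_i(\CCC-D_{-i})$. For any other
$h'\in T$, the set $h'V_{h'}$ lies in some $hB_j$ with $j\ne i$, so it
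misses $hD_i$. This proves the claim. By Lemma \ref{lemma.agree}(1), $c_T$
is unique. Therefore $hc_T=c_{hT}$ for all $h\in H$.

Let $T_n$ be the ball of radius $n$ about the identity. The disks $hB_i$
with $h\in T_n$ and $hh_i\notin T_n$ are disjoint, and their largest
diameter $\delta_n$ tends to $0$. If $T\supset T_n$, then $c_T$ is obtained
from $c_{T_n}$ by replacing arcs within these disks, so
$\dist(c_T,c_{T_n})\le\delta_n$. Performing the replacements on a fixed
circle, we see that $c_{T_n}$ converges uniformly. Let $c_H$ be the limit,
made light. It is $H$-invariant, because $hT_{n+|h|}\supset T_n$.

All replacements made after $c_{T_1}$ take place within $\bigcup_iD_i$. So
$c_H$ agrees with $c$ over $U$, and $\dist(c,c_H)\le\delta_0<\eps$. By
Definition \ref{def.balanced}(i) and invariance, $c_H$ agrees with $\kappa$
near every point outside the limit set. The limit set is totally
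disconnected and $c_H$ is light, so the preimage of the limit set is nowhere
dense. Hence $c_H$ is good.
\end{proof}

\section{From a Schottky group to a subgroup of finite index}
\label{sec.spread}

\begin{proposition}
\label{prop.spread}
Let $H\subset\Gamma$ be a Schottky group with limit set $\Lambda$. Let $c_H$
be an $H$-invariant good curve which agrees with $\kappa$ near every point
of $\CCC-\Lambda$. Then $c_H$ is a limit of light curves, each invariant
under a subgroup of finite index in $\Gamma$.
\end{proposition}

This section is devoted to the proof. Let $C\subset\HH^3$ be the convex hull
of $\Lambda$, so that $C/H$ is compact. Since any two visual metrics are
bi-Lipschitz equivalent, we may assume $o\in C$.

\begin{lemma}
\label{lemma.far}
There is $R_0>0$ such that $c_H$ agrees with $\kappa$ over every open disk
whose half-space is at distance at least $R_0$ from $C$.
\end{lemma}

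\begin{proof}
Let the distance be $t>0$, attained at $u\in C$. Seen from $u$, the disk has
radius $2\arctan e^{-t}$, and its center makes an angle of at least $\pi/2$
with every point of $\Lambda$. After applying an element of $H$, we may
assume that $u$ lies within a fixed distance of $o$. Then the center lies in
a fixed compact subset of $\CCC-\Lambda$, and the Lebesgue number lemma
applies.
\end{proof}

Let $R$ be large compared with $R_0$. The elements $\gamma\in\Gamma$ with
$d(C,\gamma C)<R$ form finitely many double cosets of $H$. By Agol
\cite{Agol}, every finitely generated subgroup of $\Gamma$ is an
intersection of subgroups of finite index. So there is a subgroup
$\Gamma'\supset H$ of finite index which contains none of these double
cosets other than $H$.

For $b=\gamma H\in\Gamma'/H$, put $\Lambda_b=\gamma\Lambda$, $C_b=\gamma C$
and $c_b=\gamma c_H$. Distinct hulls $C_b$ are at distance at least $R$. Let
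$u_b$ be the point of $C_b$ nearest to $o$, and put $t_b=d(o,u_b)$. Only
finitely many $t_b$ lie below any given bound. We order $\Gamma'/H$ so that
$t_b$ is non-decreasing. The first element is the coset $H$.

For $b\ne H$, consider the plane orthogonal to $[o,u_b]$ at distance $R_0$
from $u_b$. Let $D_b$ be the closed disk at infinity on the side away from
$o$. Its radius is $r_b=2\arctan e^{R_0-t_b}$, and it contains $\Lambda_b$.
By Lemma \ref{lemma.far},
\begin{equation}
\label{eq.outside}
\text{$c_b$ agrees with $\kappa$ over $\CCC-D_b$.}
\end{equation}
Let $B_b$ be the concentric open disk of radius $2r_b$.

\begin{lemma}
\label{lemma.sparse}
If $R$ is large enough, then the following hold.
\begin{enumerate}[\normalfont(1)]
\item
If $a<b$, then $B_b$ misses $\Lambda_a$, and $c_a$ agrees with $\kappa$ over
$B_b$.
\item
If $H\ne a<b$ and $B_b$ meets $D_a$, then $B_b\subset B_a$.
\item
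A connected finite union of disks $D_b$ is contained in $B_a$, where $a$ is
the first index which occurs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $N$ be the closed $R_0$-neighborhood of the half-space of $B_b$. It
is convex, and its nearest point to $o$ is within $2R_0+1$ of $u_b$. By Lemma
\ref{lemma.far}, it suffices to show that $N$ misses $C_a$. Suppose
$w\in N\cap C_a$. A geodesic from $o$ to a point of a closed convex set
passes within distance $1$ of the point of that set nearest to $o$. So
$[o,w]$ contains points $m_a$ and $m_b$ with $d(m_a,u_a)\le1$ and
$d(m_b,u_b)\le2R_0+2$. Since $t_a\le t_b$, the point $m_b$ is within $2R_0+3$
of $[m_a,w]$. This segment lies within $1$ of $C_a$. Hence
$R\le d(u_b,C_a)\le4R_0+6$, which is false for large $R$.

(2) The angle between $u_a$ and $u_b$ at $o$ is at most $3r_a$. Hence
\[
R\le d(u_a,u_b)\le3r_a\sinh t_a+(t_b-t_a)\le3e^{R_0}+(t_b-t_a).
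\]
For large $R$ this gives $4r_b<r_a$, and so $B_b\subset B_a$.

(3) Omit $D_a$. By induction, each component of the union of the other disks
lies in some $B_b$ with $b>a$. It meets $D_a$, so (2) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.spread}]
For each finite set $F\subset\Gamma'/H$, we construct a good curve $c^F$
with the following properties.
\begin{enumerate}[(a)]
\item
It agrees with $c_b$ near each point of $\Lambda_b$ for $b\in F$, and with
$\kappa$ near every other point.
\item
It agrees with $\kappa$ over $B_{b'}$, for every $b'\ne H$ which is later
than all members of $F$.
\end{enumerate}
Put $c^{\emptyset}=\kappa$ and $c^{\{H\}}=c_H$. These satisfy (a) and (b),
by Lemma \ref{lemma.sparse}(1). Suppose that $c^F$ has been constructed, and
that $b\ne H$ is later than all members of $F$. By (b) and
\eqref{eq.outside}, both $c^F$ and $c_b$ agree with $\kappa$ over $B_b-D_b$.
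Lemma \ref{lemma.agree}(3) gives a good curve $c^{F\cup\{b\}}$ which agrees
with $c^F$ outside $D_b$ and with $c_b$ over $B_b$. It satisfies (a),
because $B_b$ misses $\Lambda_a$ for $a\in F$. To check (b), let $b'>b$. If
$B_{b'}$ misses $D_b$, we use (b) for $c^F$. Otherwise $B_{b'}\subset B_b$
by Lemma \ref{lemma.sparse}(2), and we use Lemma \ref{lemma.sparse}(1).

By Lemma \ref{lemma.agree}(1), property (a) determines $c^F$. Since (a)
refers neither to $o$ nor to the ordering, we have
\begin{equation}
\label{eq.equivariant}
\gamma c^F=c^{\gamma F}\qquad(\gamma\in\Gamma').
\end{equation}

For $t\ge0$, put $F_t=\{b\mid t_b\le t\}$. If $F\supset F_t$, then $c^F$ and
$c^{F_t}$ agree outside the union of the disks $D_b$ with $b\in F-F_t$. By
Lemmas \ref{lemma.sparse}(3) and \ref{lemma.agree}(2),
\[
\dist(c^F,c^{F_t})\le\sup_{t_b>t}4r_b\le8e^{R_0-\max(t,R)}.
\]
Hence $c^{F_t}$ converges, as $t\to\infty$, to a light curve $c$ with
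$\dist(c,c_H)\le8e^{R_0-R}$. For $\gamma\in\Gamma'$ and any $t$, the set
$\gamma F_s$ contains $F_t$ when $s$ is large. So $\gamma c=c$ by
\eqref{eq.equivariant}. Since $R$ can be taken arbitrarily large, the
proposition follows.
\end{proof}

\section{Balanced diagrams}
\label{sec.diagram}

It remains to approximate an arbitrary sphere-filling curve by a balanced
rearrangement. In this section, we construct the planar pattern which the
rearrangement is to follow. The group $\Gamma$ enters only through the
number $p$.

A \textit{diagram} is a finite connected directed graph embedded in $\CCC$,
whose edge ends are alternately incoming and outgoing around each vertex,
together with an Eulerian circuit. We regard it as a curve by following the
circuit. Each face is an open disk with coherently directed boundary. It is
a \textit{left} or a \textit{right} face according to the side of its edges
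on which it lies, and its corners are called left or right accordingly.

Parametrize the circuit by $\RR/\ZZ$. A corner lies between an incoming end
and an outgoing end. Its \textit{jump} is the time, in $[0,1)$, from the
arrival by the former to the departure by the latter. For a face $F$, let
$w(F)$ be the total time spent on its edges plus the sum of the jumps of its
corners. This is a positive integer. We say that $F$ is \textit{monotone} if
$w(F)=1$. This happens exactly when its edges have the same cyclic order on
$\partial F$ as in the circuit.

A \textit{labeling} of a vertex of valence $2k$ is a numbering $1,\dots,2k$
of its ends, consecutively around the vertex, such that the corner between
the ends $2i$ and $2i+1$ is a left corner. It has \textit{type $+$} or
\textit{type $-$} according as the odd ends are incoming or outgoing. Every
vertex has labelings of both types. The \textit{state} of a labeled vertex
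is the cyclic order in which the circuit runs through its ends.

\begin{definition}
\label{def.diagram}
A diagram with labeled vertices of valence $2p$ is \textit{balanced} if it
satisfies the following conditions.
\begin{enumerate}[(i)]
\item
There are $V\ge1$ vertices of each type, and there is a state-preserving
bijection between those of type $+$ and those of type $-$.
\item
Every face is monotone.
\item
The number of left faces is $1+(p-1)V$.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop.diagram}
Let $f$ be a surjective curve and let $\eps>0$. Then there is a balanced
diagram $G$, with $\dist(f,G)<\eps$, all of whose faces have diameter less
than $\eps$.
\end{proposition}

A \textit{triple-crossing curve} is a diagram whose circuit is a smooth
immersion and whose vertices are transverse triple points. We use the
following theorem of D.~Thurston \cite[Theorem 3]{DThurston}. Suppose that
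points on the boundary of a disk are marked alternately `in' and `out'. Then
every bijection from the in-points to the out-points is realized by immersed
directed arcs in the disk, with no closed strands, whose only intersections
are transverse triple points at which the directions alternate.

\begin{lemma}
\label{lemma.triple}
Every surjective curve $f$ is a limit of triple-crossing curves whose largest
face diameter tends to $0$.
\end{lemma}

\begin{proof}
Take a triangulation of $\CCC$ of mesh less than $\eta$, and divide the
circle into arcs whose images have diameter less than $\eta$. For each
division point, choose a vertex of a triangle containing its image. Replace
each arc by an edge path between the chosen vertices which uses exactly the
edges of the triangles meeting its image. We obtain a closed edge path at
distance $O(\eta)$ from $f$. Since $f$ is onto, it uses every edge. As a
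$1$-cycle it is a boundary, say $\sum n_\tau\partial\tau$. For each triangle
$\tau$, insert the loop $\partial\tau$, traversed $-n_\tau$ times, at one of
the original visits to a vertex of $\tau$. The distance from $f$ is still
$O(\eta)$, and now every edge is used equally often in the two directions.

Thicken the vertices to small disks. Replace each edge by parallel strands,
one for each passage, with alternating directions. We arrange that, looking
along the edge from either end, the rightmost strand points forward. Then
the strands are alternately incoming and outgoing around each vertex disk.
Inside the disk, we join them as the edge path prescribes, using Thurston's
theorem.

Finally, we close each gap between adjacent strands on the boundary of a
vertex disk. Push one of the two strands across the gap and let it make a
small curl, whose double point lies on the other strand and whose loop lies
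beyond it. Since the strands have opposite directions, the directions
alternate at the new triple point. Every face now lies near a single vertex
disk, edge or triangle, and so it has diameter $O(\eta)$.
\end{proof}

Give each vertex of a triple-crossing curve a labeling of type $+$. The three
passages through it are $(1,4)$, $(3,6)$ and $(5,2)$, so its state is one of
\[
\pi_1=(1,4,3,6,5,2),\qquad\pi_2=(1,4,5,2,3,6).
\]
The left corners lead from the ends $1,3,5$ to the ends $6,2,4$,
respectively. Hence, in the state $\pi_1$, the three left jumps add up to $1$
and the three right jumps add up to $2$. In the state $\pi_2$, it is the other
way round. The following count is the key to the proof of the main theorem.

\begin{lemma}
\label{lemma.Whitney}
Suppose a triple-crossing curve has $n_i$ vertices in the state $\pi_i$.
Then it has $1+2n_2$ left faces and $1+2n_1$ right faces, and
\[
\sum_{F\ \mathrm{left}}(w(F)-1)=n_1,\qquad
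\sum_{F\ \mathrm{right}}(w(F)-1)=n_2.
\]
\end{lemma}

\begin{proof}
Put $V=n_1+n_2$, and let $L$ be the number of left faces. Delete a point of a
right face, and regard the curve as lying in the oriented plane. The
boundary of each left face turns through $2\pi$. At each vertex, the exterior
angles of the three left corners add up to $2\pi$. Since each edge lies on
exactly one left face, the curve has rotation number $L-V$.

Start the curve on an edge of the unbounded face, which lies on its right.
Whitney's formula \cite[Theorem 2]{Whitney} says that the rotation number is
$1$ plus a sum of signs, one for each double point. The sign is $+1$ or $-1$
according as the direction of the second passage points to the right or to
the left of that of the first. A triple point counts as three double points.
In the state $\pi_1$, each passage points to the left of the cyclically
preceding one, so the total is $-1-1+1=-1$. In the state $\pi_2$, it is
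$+1$. Thus $L-V=1-n_1+n_2$, that is, $L=1+2n_2$. By Euler's formula there are
$2V+2$ faces, so $1+2n_1$ of them are right faces.

Adding up times and jumps, we find that the sum of $w(F)$ is $1+n_1+2n_2$
over the left faces and $1+2n_1+n_2$ over the right faces. The lemma follows
by subtraction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.diagram}]
Start with a triple-crossing curve given by Lemma \ref{lemma.triple}, with
its $V=n_1+n_2$ vertices labeled with type $+$.

Suppose a face $F$ is not monotone. Then there are points $a,b,c$, on three
of its edges, which occur in this order on $\partial F$ and in the order
$a,c,b$ in the circuit. Join them by a tripod in $F$, and collapse the tripod
to a new vertex of valence $6$. The face $F$ is divided into three faces. The
new corners of these faces jump from $a$ to $c$, from $c$ to $b$ and from $b$
to $a$, and these jumps add up to $1$. So the sum of $w-1$ over the three
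faces is $w(F)-2$. The faces on the other side of $a$, $b$ and $c$ acquire
only corners of jump $0$.

Give the new vertex a labeling of type $-$. If $F$ is a left face, then the
passages are $(2,1)$, $(4,3)$ and $(6,5)$. The left corners lead from $2,4,6$
to $3,5,1$, and their jumps add up to $1$. So the state is
$(2,1,4,3,6,5)=\pi_1$. If $F$ is a right face, then the passages are $(2,3)$,
$(4,5)$ and $(6,1)$. The right corners lead from $2,4,6$ to $1,3,5$, and in
the same way the state is $(6,1,4,5,2,3)=\pi_2$.

Repeat this operation until every face is monotone. By Lemma
\ref{lemma.Whitney}, it is performed exactly $n_1$ times in left faces and
$n_2$ times in right faces. Hence there are now $n_i$ vertices of each type
in the state $\pi_i$. The number of left faces is $1+2n_2+2n_1=1+2V$. The
tripods can be chosen disjointly in the original faces, and collapsed within
disjoint small neighborhoods. So the curve moves only slightly, and the faces
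remain small.

It remains to raise the valence from $6$ to $2p$. At a vertex of type $+$,
insert $p-3$ small loops, side by side, in the corner between the ends $5$
and $6$. Their ends are labeled $(6,7),\dots,(2p-2,2p-1)$, and the old end
$6$ is renamed $2p$. The circuit runs through the loops, in order, just
before it leaves by that end. At a vertex of type $-$, insert $p-3$ loops in
the corner between the ends $6$ and $1$, with ends $(7,8),\dots,(2p-1,2p)$.
The circuit runs through them, in order, just after it arrives by the end
$6$.

In both cases, the state changes by the substitution of $6,7,\dots,2p$ for
$6$. So Definition \ref{def.diagram}(i) holds. In the face which receives the
loops, one edge is replaced by several edges which are consecutive in the
circuit, and each new face has a single edge. So (ii) holds. The new faces
are left faces at vertices of type $+$ and right faces at vertices of type
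$-$. So there are $1+2V+(p-3)V$ left faces, and (iii) holds.
\end{proof}

\section{Realizing a diagram by a rearrangement}
\label{sec.realize}

\begin{proposition}
\label{prop.realize}
Let $G$ be a balanced diagram whose faces have diameter less than $\eps$,
where $\eps$ is small. Then there is a balanced rearrangement $c$ with
$\dist(c,G)=O(\eps)$, the implied constant being absolute.
\end{proposition}

\begin{proof}
\textit{Step 1: Placing the vertices.}
The orbits $\Gamma g_0^\pm$ are dense in $\CCC$. By Lemma \ref{lemma.arcs}
and Convention \ref{conv.orient}, the arcs $\alpha_j$ form a labeled vertex
of type $\pm$ at $g_0^\pm$. So, by the Schoenflies theorem, we can move $G$
by an arbitrarily small homeomorphism to achieve the following. Each vertex
$v$ of type $\pm$ is a point $\gamma_vg_0^\pm$, with $\gamma_v\in\Gamma$, and
its end $j$ runs along $\gamma_v\alpha_j$ near $v$. Let $Z_0$ be the vertex
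set of $G$.

Choose small disjoint neighborhoods $N_v$ of the vertices. Choose disjoint
connected open neighborhoods $W_e\subset\CCC-Z_0$ of the open edges $e$, with
$W_e$ within $\eps$ of $e$. We may assume that $W_e\cap N_v$ lies in the
union of the sets $\gamma_vU_j$, where $(v,j)$ runs over the ends of $e$ at
$v$.

For each end $(v,j)$ of $e$, choose a closed arc
$J_{v,j}\subset\gamma_v\overline{I_j}$ with image in $N_v$, having one
endpoint over $v$ and the other, its \textit{free} endpoint, over $W_e$. This
is possible by \eqref{eq.interior}. These arcs have disjoint interiors. Again
by \eqref{eq.interior}, $J_{v,j}$ misses $\kappa^{-1}(W_{e'})$ for $e'\ne e$.

\smallskip
\textit{Step 2: Realizing the edges.}
Let $K_e\subset W_e$ be a path joining the images of the two free endpoints
belonging to $e$. By (G2), we can choose a finite set
$Z_1\subset X^+\cup X^-$ so that, for $Z=Z_0\cup Z_1$, every closed cell of
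$G_Z$ which meets $q^{-1}(K_e)$ is mapped into $W_e$. Since $q^{-1}(K_e)$ is
connected, the boundaries of these cells form a connected union of directed
cycles. Within such a union, any point can be reached from any other by a
directed path.

Adding the two arcs $J_{v,j}$, we obtain a directed edge path in $G_Z$ which
begins and finishes with the same labeled ends as $e$, and which meets $Z_0$
only at its endpoints. We shorten it so that no edge is repeated, and call it
$P_e$. Each edge of $P_e$ is mapped into $W_e$ or lies in one of the two arcs.
Hence distinct paths $P_e$ have no common edge.

At a vertex in $Z_1$ there are four ends, alternately incoming and outgoing.
So each of the two ways of pairing incoming with outgoing ends is realized by
a planar smoothing of the vertex. Choose pairings consistent with the paths
$P_e$, and smooth all vertices in $Z_1$. We obtain in $\Sigma_Z$ a graph
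$G_1$, with edges $P_e$, and some disjoint circles. By (G1), the graph $G_1$
is isomorphic to $G$ by a map which preserves the labels and the left
corners. Therefore its faces correspond to those of $G$.

The faces of $G_1$ have small images. Indeed, the boundary of a face $\Omega$
is mapped into a closed round disk $B$ of radius $3\eps$. The set
$q^{-1}(\CCC-B)$ is connected and misses $\partial\Omega$. It contains a
vertex of $G_1$, because $Z_0$ is $\eps$-dense. So it misses $\Omega$, and
$q(\Omega)\subset B$.

\smallskip
\textit{Step 3: Absorbing the circles.}
Since $G_Z$ is connected, as long as a circle remains, there is a vertex in
$Z_1$ at which a circle meets an edge of the current graph. Changing the
pairing there splices the circle into that edge. By induction, every circle
spliced into $P_e$ lies in one of the two faces of $G_1$ adjacent to $P_e$.
In the end we obtain a graph $G_2$, isomorphic to $G$ in the same way as
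$G_1$, which uses every edge of $G_Z$ exactly once. Running through its edges
in the order of the circuit of $G$ gives a rearrangement $c$. Each edge of
$G$ and the corresponding arc of $c$ lie in a common set of diameter
$O(\eps)$. So $\dist(c,G)=O(\eps)$.

\smallskip
\textit{Step 4: Counting the changed pairings.}
Each smoothing joins either the two left corners or the two right corners at
its vertex, and so lowers the number of complementary regions by at most one.
By Euler's formula, $G_2$ has exactly $|Z_1|$ fewer faces than $G_Z$. Hence
every smoothing joins two distinct regions, and each face of $G_2$ is a union
of cells joined in the pattern of a tree.

Let $m^\pm$ be the number of vertices in $Z_1\cap X^\pm$ at which the pairing
used by $c$ differs from that used by $\kappa$. The pairing used by $\kappa$
joins the left corners at a point of $X^+$ and the right corners at a point
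of $X^-$. The pieces over $Z$ in $\DD_+$ are $V$ polygons with $p$ sides and
$|Z_1\cap X^+|$ leaves. So $G_Z$ has $1+(p-1)V+|Z_1\cap X^+|$ left cells, and
the number of left faces of $G_2$ is
\[
1+(p-1)V+|Z_1\cap X^+|-\bigl(|Z_1\cap X^+|-m^+\bigr)-m^-.
\]
By Definition \ref{def.diagram}(iii), we conclude that $m^+=m^-$.

\smallskip
\textit{Step 5: The defects of $c$.}
The $\kappa$-preimage of a small neighborhood of $z\in\CCC$ lies in short
arcs on the two sides of the finitely many points of $\kappa^{-1}(z)$. Hence
two rearrangements agree near $z$ if they run through these short arcs in the
same cyclic order.

Suppose $z\notin Z$. We have to show that $\kappa^{-1}(z)$ has the same cyclic
order in $c$ as in $S^1$. This is clear unless $q^{-1}(z)$ is a polygon. In
that case, its vertices lie on the boundary of a single cell, in their order
on $S^1$. By Step 4, they lie in the same order on the boundary of a face of
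$G_2$. This face is monotone, by Definition \ref{def.diagram}(ii). So $c$
agrees with $\kappa$ near $z$.

Suppose $z\in Z_1$. If the pairing at $z$ is that of $\kappa$, then $c$ agrees
with $\kappa$ near $z$. Otherwise, write $z=\gamma g_1^\pm$. Then $c$ agrees
near $z$ with $\gamma\kappa_{g_1,(1,4,3,2)}$. Since $m^+=m^-$, these points
can be matched in pairs as in Definition \ref{def.balanced}.

Finally, near $v\in Z_0$, the curve $c$ agrees with
$\gamma_v\kappa_{g_0,\pi}$, where $\pi$ is the state of $v$ in $G$. These
points are matched by Definition \ref{def.diagram}(i). Hence $c$ is balanced.
\end{proof}

\section{The main theorem and its consequences}
\label{sec.main}

\begin{theorem}
\label{maintheorem}
Let $\Gamma\subset\PSL(2,\CC)$ be a cocompact Kleinian group, let
$f:S^1\to\CCC$ be a continuous surjection, and let $\eps>0$. Then there are a
torsion-free subgroup $\Gamma'$ of finite index in $\Gamma$, a minimal action
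$\rho:\Gamma'\to\operatorname{Homeo}_+(S^1)$, and a continuous map
$c:S^1\to\CCC$, satisfying the following conditions.
\begin{enumerate}[\normalfont(1)]
\item
$c\circ\rho(\gamma)=\gamma\circ c$ for every $\gamma\in\Gamma'$.
\item
The distance between $c(s)$ and $f(s)$ is less than $\eps$ for every
$s\in S^1$.
\item
Almost every point of $\CCC$ has exactly one $c$-preimage.
\end{enumerate}
Thus the uniform closure of the set of Cannon-Thurston maps of the subgroups
of finite index in $\Gamma$ is the set of all continuous surjections
$S^1\to\CCC$.
\end{theorem}

\begin{proof}
By Selberg's lemma and Agol's virtual fibering theorem \cite{Agol}, we may
assume that $\Gamma$ is as in Section \ref{sec.CT}. By Propositions
\ref{prop.diagram} and \ref{prop.realize}, there is a balanced rearrangement
at distance less than $\eps/3$ from $f$. Proposition \ref{prop.Schottky}
gives a Schottky group $H$ and a curve $c_H$ with $\dist(f,c_H)<2\eps/3$. Let
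$\eta$ be the constant of Lemma \ref{lemma.action} for $c_H$. Proposition
\ref{prop.spread} gives a light curve $c$, invariant under a subgroup
$\Gamma'$ of finite index, with $\dist(c,c_H)<\min(\eta,\eps/3)$. We
parametrize $c$ so that (2) holds. Lemma \ref{lemma.action} then gives
$\rho$, (1) and (3). The last assertion follows, since a uniform limit of
surjections is a surjection.
\end{proof}

We recall two results in order to compare these curves with those of flows.
For a quasigeodesic flow on a closed hyperbolic $3$-manifold, Frankel
\cite{Frankel} (see also Fenley \cite{Fenley2}) compactifies a complete
transversal of the lifted flow to a closed disk. He shows that its embedding
in $\HH^3$ extends continuously, and that the boundary map is an invariant
Peano curve. We call this the \textit{curve of the flow}. The map $\kappa$ is
the curve of a suspension flow.

Given $\rho$ and $c$ satisfying (1) and (3), with $\rho$ minimal, Fenley, Mann
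and Potrie \cite[Theorem 1.2]{FMP} construct a codimension-one topological
Anosov flow on the $4$-manifold $(\HH^3\times S^1)/\Gamma'$. Its weak stable
leaves are the images of the sets $\HH^3\times\{s\}$, and it is orbit
equivalent to a smooth Anosov flow, which we denote by $\Psi(c)$.

\begin{corollary}
\label{cor.exotic}
Every closed hyperbolic $3$-manifold has a finite cover $\HH^3/\Gamma'$ with a
minimal action $\rho$ and a curve $c$, satisfying {\normalfont(1)} and
{\normalfont(3)}, for which the following hold.
\begin{enumerate}[\normalfont(i)]
\item
The curve $c$ is not a uniform limit of Jordan curves, and it is not the
boundary map of any embedding of the open disk in $\HH^3$.
\item
The action $\rho$ is not conjugate to the circle action of any quasigeodesic
flow on $\HH^3/\Gamma'$, nor to a lift of such an action to a finite cover of
the circle.
\item
The Anosov flow $\Psi(c)$ is not orbit equivalent to any flow which the same
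construction yields from the curve of a quasigeodesic flow on a closed
hyperbolic $3$-manifold, or from a finite cover of such a curve.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose a surjection $f$ which runs along the segments $[-1,1]$ and $[-i,i]$
of $\CC$ on two disjoint arcs $A_1$ and $A_2$. Apply Theorem
\ref{maintheorem}, with $\eps$ so small that $|c-f|<1/10$ on $A_1\cup A_2$.

(i) For any map close to $c$, the images of $A_1$ and $A_2$ intersect. So $c$
is not a limit of Jordan curves. Let $\Phi$ be a continuous extension of $c$
to the closed unit disk which maps the open disk into
$\HH^3=\CC\times\RR_+$. For small $\eta>0$, consider the map
\[
A_1\times A_2\times[0,\eta]\to\RR^3,\qquad
(s,t,r)\mapsto\Phi((1-r)s)-\Phi((1-\eta+r)t).
\]
Its first coordinate has opposite signs at the two ends of $A_1$, and its
second coordinate has opposite signs at the two ends of $A_2$. Its third
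coordinate is negative for $r=0$ and positive for $r=\eta$. By the
Poincar\'e-Miranda theorem it has a zero, and there $0<r<\eta$. So $\Phi$ is
not injective on the open disk.

(ii) The action $\rho$ determines $c$. Indeed, let $c'$ be another equivariant
map. By minimality, $c'$ is light. Given $\gamma\in\Gamma'-\{1\}$, choose $s$
with $c(s)\ne\gamma^-$ and $c'(s)\ne\gamma^-$. Both maps send any accumulation
point of $\rho(\gamma)^ns$, as $n\to+\infty$, to $\gamma^+$. So the closed
invariant set on which $c=c'$ is non-empty, and hence it is the whole circle.
Now $c$ is not the curve of a flow, by (i), and it is not a non-trivial cover
of another curve, by (3).

(iii) An orbit equivalence preserves the codimension-one weak foliation. So
it conjugates the actions of the fundamental groups on the lines of leaves in
the universal covers. The subgroup of the circle fiber is the unique maximal
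normal cyclic subgroup. Dividing by it, we obtain a conjugacy between the
circle actions, with respect to an isomorphism of the $3$-manifold groups. By
Mostow rigidity, this isomorphism is induced by an isometry. This contradicts
(ii).
\end{proof}

\begin{remark}
The proof gives no useful bound on the index of $\Gamma'$, and it does not
classify the Cannon-Thurston maps of a single manifold. It also does not
cover cusped manifolds, where a parabolic fixed point has infinitely many
preimages and Step 5 of Proposition \ref{prop.realize} would need a further
argument. It does apply to the closed hyperbolic manifolds and orbifolds
obtained by Dehn filling the once-punctured-torus bundles of \cite{DS}.
\end{remark}

\end{document}
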